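\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{conftheorem}{Conformal Theorem}
\newtheorem*{maincorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Noncoplanar constant mean curvature surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Alexandrov-embedded constant mean curvature surfaces with genus zero and $k$ ends, assuming no symmetry. The monodromy of the conjugate cousin of such a surface is a $k$-gon in the three-sphere. We prove that every $k$-gon with nonzero sides occurs, leaving aside only the one that runs back and forth between two antipodal points. We also prove that necksizes satisfying the strict spherical polygon inequalities occur on every punctured sphere with a short enough pants decomposition. The number of such surfaces is unbounded, which answers a question of Kusner in the negative.
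\end{abstract}
\maketitle

\section*{Introduction}

Embedded constant mean curvature surfaces of finite topology are well understood at infinity. Much less is known about which global invariants they can have. Singular perturbation, begun by Kapouleas~\cite{kap} and continued in \cite{mp,mpp,tra}, needs no symmetry but produces small necks. The end-to-end gluing of Ratzkin~\cite{rat} and of Jleli and Pacard~\cite{jp} allows large necks, but has been used to construct examples rather than to prescribe invariants. The conjugate surface method gives exact and complete answers when there is a mirror plane. With it, Gro{\ss}e-Brauckmann, Kusner and Sullivan~\cite{gks1,gks2} classified the genus-zero surfaces with coplanar ends, and found exactly which spherical polygons belong to them. Our aim is to remove the mirror plane from the existence part of their theory.

We write CMC for mean curvature $1$, the value on the unit sphere. A properly immersed CMC surface of finite topology is \emph{Alexandrov-embedded} if its ends are embedded and it bounds, on its mean convex side, a properly immersed three-manifold. In this paper a \emph{$k$-unduloid} is such a surface with genus zero and $k\ge3$ labeled ends. The space of $k$-unduloids modulo rigid motions is denoted by $\M_{0,k}$.

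Korevaar, Kusner and Solomon~\cite{kks} proved that each end converges exponentially, with all derivatives, to a Delaunay unduloid. The length $n_i\in(0,\pi]$ of a neck of that unduloid is the \emph{necksize} of the end, and the end is \emph{cylindrical} when $n_i=\pi$. They also proved that a $k$-unduloid lying in a slab has a mirror plane containing the axes of its ends. Such a surface is called \emph{coplanar}.

Every CMC surface is locally isometric to a minimal surface in the group $\Sp^3$ of unit quaternions, its conjugate cousin~\cite{law}. Continuation along a loop changes the cousin by a left translation. A \emph{standard system} on a $k$-unduloid consists of simple loops $c_1,\dots,c_k$, disjoint except for their base point, such that $c_i$ surrounds the $i$th end and $c_1\cdots c_k$ is null-homotopic. The corresponding translations $g_1,\dots,g_k$ satisfy
\[
 g_1\cdots g_k=1,\qquad |g_i|=n_i,
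\]
where $|g|:=\dist(1,g)$. So the partial products of the $g_i$ are the vertices of a closed polygon in $\Sp^3$ whose sides are the necksizes. For a coplanar surface and suitable loops, this polygon lies in a great two-sphere and is the one studied in~\cite{gks2}.

\begin{maintheorem}
Let $k\ge3$, and let $g_1,\dots,g_k\in\Sp^3\smallsetminus\{1\}$ have product $1$. Assume they are not all equal to $-1$. Then some $k$-unduloid has cousin monodromy $(g_1,\dots,g_k)$ along a standard system. If the $g_i$ do not all commute, and at least four of them differ from $-1$, there are infinitely many such $k$-unduloids.
\end{maintheorem}

No smallness or genericity is assumed: cylindrical ends, reducible monodromy and finite monodromy are all covered.

Our second result prescribes the conformal structure. By a theorem of Biswas~\cite{bis}, a vector $n\in[0,\pi]^k$ has the form $(|g_1|,\dots,|g_k|)$ with $g_1\cdots g_k=1$ if and only if
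\[
 \sum_{i\in S}n_i\le\sum_{i\notin S}n_i+(\#S-1)\pi
 \qquad\text{for all } S\subset\{1,\dots,k\} \text{ with } \#S \text{ odd}.
\]
These inequalities define a polytope $\Delta_k$, which therefore contains the necksize vector of every $k$-unduloid. Every punctured sphere underlies some $k$-unduloid \cite{mpp,kus}, but the necksizes in these constructions are small. Kusner~\cite[Sect.~4]{kus} asked how the possible necksizes depend on the conformal structure, and how they are related to $\Delta_k$. He also asked whether at most $2^{|\chi|}=2^{k-2}$ surfaces can share both data, as is true for $k=3$.

\begin{conftheorem}
Let $k\ge4$ and let $n$ be an interior point of $\Delta_k$. There are $\varepsilon,c>0$ with the following property. Let $X$ be a Riemann sphere with $k$ labeled punctures whose hyperbolic metric has $k-3$ disjoint simple closed geodesics of lengths $\lambda_1,\dots,\lambda_{k-3}<\varepsilon$. Then at least
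\[
 \frac{c}{\lambda_1\cdots\lambda_{k-3}}
\]
pairwise noncongruent $k$-unduloids are conformal to $X$ and have necksizes $n$.
\end{conftheorem}

\begin{maincorollary}
For every $k\ge4$, the number of $k$-unduloids with given conformal structure and necksizes has no bound in terms of $k$. As $X$ degenerates along a pants decomposition, the necksizes realized on $X$ eventually include any given interior point of $\Delta_k$.
\end{maincorollary}

All surfaces in both theorems lie in one connected component of $\M_{0,k}$, which also contains every coplanar surface (Proposition~\ref{pr:component}).

These results fall short of a classification. They extend the existence half of~\cite{gks2}, and they leave open whether $\M_{0,k}$ is connected or smooth. We do not treat the tuple $(-1,\dots,-1)$, nor do we decide whether the number in the Corollary is always finite.

The Main Theorem should be compared with the theorem of Gallo, Kapovich and Marden~\cite{gkm} on the monodromy of complex projective structures. We borrow their plan of choosing a pants decomposition adapted to the representation. Our coordinates on polygons are the spherical version of the bending coordinates of Kapovich and Millson~\cite{km}. The analytic step is a variant of the gluing in \cite{rat,jp}. It is proved here in full, since we need continuous families in which the remaining ends, including the cylindrical ones, keep their necksizes exactly. Monodromy has been used to construct CMC surfaces by loop group methods in \cite{skkr,tra}, for three ends and for small necks respectively.

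Section~1 defines the monodromy and computes it for coplanar surfaces. Section~2 studies the coplanar surfaces that serve as building blocks, using their nondegeneracy~\cite{gkkrs}. Section~3 joins blocks along long unduloid tubes, each of which carries two continuous parameters, a necksize and a twist. In Sections~4 and~5, degree arguments in these parameters prescribe first the monodromy and then the conformal structure.

\section{The polygon of a $k$-unduloid}

\subsection{Unduloids}

We identify $\R^3$ with the imaginary quaternions. Given $n\in(0,\pi]$, put $a=n/2\pi$ and $b=1-a$. Define $r>0$ and $z$ by
\[
 r(s)^2=a^2\cos^2s+b^2\sin^2s,\qquad z'=\frac{r^2+ab}{r},\qquad z(0)=0 .
\]
The unduloid of necksize $n$ is
\[
 U_n(s,\theta)=r(s)\cos\theta\,\qi+r(s)\sin\theta\,\qj+z(s)\,\qk .
\]
Its metric is $ds^2+r^2d\theta^2$, and we denote its inward normal by $\nu_n$. In these coordinates the period is $\pi$ for every $n$, and the necks are the circles $s\in\pi\Z$. By Gauss's formula for the arithmetic-geometric mean, one period has conformal modulus
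\begin{equation}\label{eq:mu}
 \mu(n)=\int_0^\pi\frac{ds}{2\pi r}
 =\frac1{2\operatorname{agm}(a,b)}
 =\frac1{2\operatorname{agm}\big(\tfrac12,\sqrt{a(1-a)}\big)} .
\end{equation}
Thus $\mu$ is smooth and strictly decreasing.

\subsection{Cousin transport}

Let $f$ be an immersion with inward normal $\nu$. Let $J$ be the rotation by $\pi/2$ with $Y\times JY=\nu$ for unit tangent vectors $Y$, and put $\omega=df\circ J$. Along a path $c$ we solve $q'=q\,\omega(c')$ with initial value $1$, and call the final value $P(c)\in\Sp^3$ the \emph{transport} along $c$.

Transport is multiplicative under concatenation. A rigid motion with rotational part $x\mapsto RxR^{-1}$ replaces $P$ by $RPR^{-1}$. Since the metric of $\Sp^3$ is bi-invariant, two immersions of the same domain satisfy
\begin{equation}\label{eq:compare}
 \dist\big(P(c),P'(c)\big)\le\int_c|\omega-\omega'| .
\end{equation}

If $f$ is CMC, the equation $d\tilde f=\tilde f\,\omega$ is integrable and its solution is the conjugate cousin \cite[Thm.~1.1]{gks1}. Then $P$ depends only on the homotopy class of the path. The \emph{monodromy} along a standard system is the tuple $g_i=P(c_i)$.

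On $U_n$ the form $\omega$ takes a constant value on the unit tangent of each meridian, and the value $-\qk$ on the unit tangent $\partial_\theta/r$ of each neck. Hence
\begin{equation}\label{eq:model}
\begin{split}
 P(\text{one period of a meridian})&=-1,\\
 P(\text{arc of angle $\tau$ on a neck})&=e^{-n\tau\qk/2\pi}.
\end{split}
\end{equation}
The loop $c_i$ is freely homotopic to circles that approach necks of the asymptotic unduloid. So \eqref{eq:compare} and \eqref{eq:model} give $|g_i|=n_i$, as claimed in the introduction.

We call a tuple \emph{realizable} if it is the monodromy of a $k$-unduloid along some standard system. Rotating the surface conjugates the tuple. Changing the standard system, and relabeling two ends, effects the \emph{braid move}
\[
 (g_i,g_{i+1})\mapsto(g_{i+1},\,g_{i+1}^{-1}g_ig_{i+1})
\]
or its inverse. These operations therefore preserve realizability.

\subsection{Coplanar surfaces}

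Let $M$ be coplanar, with mirror plane perpendicular to $\qk$ and ends labeled in cyclic order. Its upper half is a disk bounded by curves $\gamma_1,\dots,\gamma_k=\gamma_0$, where $\gamma_i$ joins end $i$ to end $i+1$. The Hopf projection $\tilde f\qk\tilde f^{-1}$ of the cousin of this disk has a constant value $p_i\in\Sp^2$ along $\gamma_i$. Let $\M_k$ be the moduli space of these surfaces.

\begin{theorem}[\cite{gks2,gkkrs}]\label{th:coplanar}
The space $\M_k$ is a connected real-analytic manifold of dimension $2k-3$. No surface in it has a nonzero square-integrable Jacobi field. The map $M\mapsto(p_1,\dots,p_k)$, to $k$-tuples modulo rotation, is a local diffeomorphism, and $\dist(p_{i-1},p_i)=n_i$. Its image consists of all tuples with distinct consecutive points that are not of the form $(p,q,\dots,p,q)$.
\end{theorem}

\begin{proposition}\label{pr:planar}
Let $g_1,\dots,g_k\ne1$ have product $1$, and suppose that the partial products $u_i=g_1\cdots g_i$ lie in a great two-sphere. Unless $g_{i+1}=g_i^{-1}$ for all $i$, the tuple is realized by a coplanar surface.
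\end{proposition}

\begin{proof}
We first compute the monodromy of a coplanar surface. Its mirror symmetry induces an anticonformal involution $\sigma$ of the domain with $f\circ\sigma=-\qk f\qk^{-1}$. Thus $\sigma^*\omega=\qk\,\omega\,\qk^{-1}$, and so $(\tilde f\circ\sigma)\qk$ again solves the cousin equation. Comparing values along $\gamma_i$, we see that the continuation of $\tilde f$ across $\gamma_i$ is given by
\[
 \tilde f(\sigma x)=p_i\,\tilde f(x)\,\qk^{-1}.
\]
Let $c_i$ leave the upper half through $\gamma_{i-1}$ and return through $\gamma_i$. These loops form a standard system, and continuation along $c_i$ multiplies $\tilde f$ on the left by $p_{i-1}p_i^{-1}$.

Now let $p_0$ be a unit quaternion orthogonal to all the $u_i$. The quaternions $p_i:=u_i^{-1}p_0$ have real part $\langle u_i,p_0\rangle=0$, so they lie in $\Sp^2$. They satisfy $p_k=p_0$ and $p_{i-1}p_i^{-1}=g_i$. Consecutive points are distinct, and the tuple alternates only if $g_ig_{i+1}=1$ for all $i$. Theorem~\ref{th:coplanar} now provides the surface.
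\end{proof}

\section{Blocks}

\begin{definition}
A \emph{block} is a coplanar $k$-unduloid with exactly three noncylindrical ends and nonabelian monodromy.
\end{definition}

Recall that three elements with product $1$ fail to commute exactly when their distances from $1$ satisfy the strict spherical triangle inequalities. In any case these distances determine the triple up to conjugation.

\subsection{The linearized problem}

Let $T$ be a block. For $s\ge-1$ we parametrize its $i$th end as
\begin{equation}\label{eq:end}
 A_i\big(U_{n_i}+w_i\,\nu_{n_i}\big),
\end{equation}
where $A_i$ is an orientation-preserving rigid motion and $w_i$ is small and decays exponentially. We arrange that the mirror symmetry acts by $\theta\mapsto-\theta$. Fix $\delta>0$, smaller than all the decay rates. Let $H^p_\delta$ be the space of functions $u$ that are locally in the Sobolev space $H^p$ and have $e^{\delta s}u\in H^p$ on each end.

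Each asymptotic unduloid has a six-dimensional space of Jacobi fields, coming from its deformations through unduloids. Cutting these off to the ends of $T$ gives a space $\W$ of dimension $6k$. Let $\mathcal L=\Delta+|A|^2$ be the Jacobi operator. By Theorem~\ref{th:coplanar}, the following result of Kusner, Mazzeo and Pollack applies to $T$.

\begin{theorem}[{\cite[Sect.~2--3]{kmp}}]\label{th:kmp}
If $\mathcal L$ has no square-integrable kernel, then for small $\delta$ the map $\mathcal L\colon H^6_\delta\oplus\W\to H^4_\delta$ is surjective. Its kernel is the tangent space to the manifold of nearby $k$-unduloids. The $\W$-component of a kernel element is the derivative of the asymptotic unduloids.
\end{theorem}

Let $\W_0\subset\W$ consist of the fields that come from rigid motions of the ends. There are five of these at a noncylindrical end and four at a cylindrical one. Hence $\W/\W_0$ has dimension $3+2(k-3)=2k-3$.

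\begin{lemma}\label{le:onto}
For a block, $\mathcal L\colon H^6_\delta\oplus\W_0\to H^4_\delta$ is surjective.
\end{lemma}

\begin{proof}
By Theorem~\ref{th:kmp} it suffices to show that the kernel of $\mathcal L$ maps onto $\W/\W_0$. Killing fields map to zero, so there is an induced linear map from the tangent space of $\M_k$ to $\W/\W_0$. Both spaces have dimension $2k-3$, and we show that this map is injective.

Let $T_t$ be a smooth curve of coplanar surfaces through $T$ whose velocity maps to zero. To first order its asymptotic unduloids move rigidly, so $n_i(t)=n_i+O(t^2)$. This holds at a cylindrical end as well. Indeed, the unduloids near a cylinder and coaxial with it are parametrized by the value of $(r-\frac12,r')$ on one cross-section, and $\pi-n$ is at most a constant times the norm of this vector.

At a cylindrical end we conclude that $p_{i-1}(t)+p_i(t)=O(t^2)$. So, to first order, each $p_i(t)$ equals one of three points $x_1(t),x_2(t),x_3(t)$ up to sign. The three remaining necksizes show that the inner products of the $x_j$ are stationary.

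Up to sign, the monodromies of the noncylindrical ends are the quotients $x_jx_{j+1}^{-1}$, with axes $x_j\times x_{j+1}$. They do not commute, so the $x_j$ are linearly independent. Their velocity is therefore an infinitesimal rotation. By Theorem~\ref{th:coplanar}, the velocity of $T_t$ in $\M_k$ vanishes.
\end{proof}

\subsection{Blocks with sources}

\begin{proposition}\label{pr:source}
Let $T$ be a block whose noncylindrical ends have necksizes $n^0\in(0,\pi)^3$. For $n$ near $n^0$ and $\varphi$ near $0$ in $H^4_\delta$, there is an immersion $T(n,\varphi)$ with mean curvature $1+\varphi$ such that $T(n^0,0)=T$ and the following hold.
\begin{itemize}
\item[(i)] For $s\ge0$ each end has the form \eqref{eq:end}. The three noncylindrical ends have necksizes $n$, and the others have necksize $\pi$.
\item[(ii)] The motions $A_i$, the functions $w_i\in H^6_\delta$, and the compact part of the immersion in $H^6$ depend smoothly on $(n,\varphi)$.
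\item[(iii)] If $\varphi$ is mirror symmetric then so is $T(n,\varphi)$, and the symmetry acts on each end by $\theta\mapsto-\theta$.
\end{itemize}
\end{proposition}

\begin{proof}
In \eqref{eq:end}, replace $n^0$ by $n$ and the $A_i$ by nearby motions $A_i'$, keeping the $w_i$ fixed. Interpolate with $T$ over $-1\le s\le0$. Then displace the result by $u\in H^6_\delta$ along a transverse field that equals $A_i'\nu_{n_i}$ for $s\ge0$. Let $\mathcal H(n,A',u)$ be the mean curvature minus $1$.

On an end, $\mathcal H=\cN_{n_i}(w_i+u)$, where $\cN_n(w)$ denotes the mean curvature minus $1$ of the normal graph of $w$ over $U_n$. The operator $\cN_n$ vanishes at $w=0$. Its coefficients are $\pi$-periodic in $s$ and smooth in $n$. Hence $\mathcal H$ is a smooth map into $H^4_\delta$.

Its derivative in $(A',u)$ at $T$ is $\frac12\mathcal L$ applied to the normal part of the variation. These normal parts fill $H^6_\delta\oplus\W_0$, so the derivative is surjective by Lemma~\ref{le:onto}. We restrict to the orthogonal complement of its kernel and solve $\mathcal H=\varphi$ by the implicit function theorem.

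All choices, including the inner product and exponential coordinates for the $A_i'$, can be made invariant under the mirror symmetry. Uniqueness then gives (iii).
\end{proof}

These surfaces are small perturbations of $T$ with solid tubular ends, so they too bound immersed balls.

\section{Gluing blocks along a tree}

\subsection{The glued surfaces}

Consider a finite tree with a block $T_v$ at each vertex. To each edge $e=vv'$ we assign a noncylindrical end of $T_v$ and one of $T_{v'}$, both with the same necksize $m^0_e$. No end is used twice, and the unused ends are called \emph{free}.

Given a vector $m=(m_e)$ near $m^0$, we write $T_v(m,\varphi)$ for the surface of Proposition~\ref{pr:source} whose assigned ends have necksizes $m_e$ and whose free ends keep their necksizes. Given integers $N_e$, we put $L_e=\pi N_e$.

\begin{proposition}\label{pr:glue}
There are a closed box $I$ centered at $m^0$ and constants $N_0,C$ with the following property. For all $m\in I$, real numbers $\tau_e$, and integers $N_e\ge N_0$, there is an Alexandrov-embedded CMC surface $M(N,m,\tau)$ of genus zero, made of a piece for each vertex and a tube for each edge.
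\begin{itemize}
\item[(i)] The piece at $v$ is congruent to $T_v(m,\varphi_v)$, with each assigned end truncated at $s=L_e-1$. Here $\|\varphi_v\|\le Ce^{-2\delta\min L_e}$. In particular the free ends keep their necksizes.
\item[(ii)] The tube at $e=vv'$ is congruent to the graph over $U_{m_e}$, for $0\le s\le4L_e$, of a small function $w$ with
\[
 |w|+|\nabla w|\le C\eta(s),\qquad \eta(s):=e^{-\delta s}+e^{-\delta(4L_e-s)}.
\]
Its coordinates agree with those on the end of $T_v$. They are related to those on the end of $T_{v'}$ by $(s,\theta)\mapsto(4L_e-s,\tau_e-\theta)$.
\item[(iii)] The surface depends continuously on $(m,\tau)$ and is $2\pi$-periodic in each $\tau_e$. It is coplanar if every $\tau_e$ lies in $\pi\Z$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $I$ and a closed ball of sources on which Proposition~\ref{pr:source} holds with uniform bounds on first derivatives. We use only sources $\varphi=(\varphi_v)$ supported in the annuli $L_e-1\le s\le2L_e+1$ of the assigned ends.

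Fix an edge $e=vv'$ and drop its index. The change of coordinates in (ii) is induced by a half-turn of $\R^3$ that preserves $U_m$. So we can place $T_v(m,\varphi_v)$ and $T_{v'}(m,\varphi_{v'})$ in such a way that their assigned ends are graphs over the same unduloid, running in opposite directions. In the tube coordinates, call the graph functions $w^-,w^+$ and the sources $\varphi^-,\varphi^+$. With $\cN=\cN_m$ we have $\cN(w^\pm)=\varphi^\pm$.

Let $\chi^-(s)$ equal $1$ for $s\le3L$ and $0$ for $s\ge3L+1$, and put $\chi^+(s)=\chi^-(4L-s)$. Let $\zeta^-(s)$ equal $1$ for $s\le2L-1$ and $0$ for $s\ge2L+1$, and put $\zeta^+=1-\zeta^-$. We choose these cutoffs with derivatives bounded independently of $L$. Define
\[
 w=\chi^-w^-+\chi^+w^+,\qquad E=\cN(w)-\varphi^--\varphi^+ .
\]
Then $E=E^0+E^-+E^+$, where
\[
 E^0=\cN(w)-\cN(\chi^-w^-)-\cN(\chi^+w^+),\qquad
 E^\pm=\cN(\chi^\pm w^\pm)-\cN(w^\pm).
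\]
By the support condition on $\varphi$, the terms $E^0$, $E^+$ and $E^-$ are supported in $[L-1,3L+1]$, $[L-1,L]$ and $[3L,3L+1]$ respectively.

Let $|\cdot|_s$ denote the norm on $[s-1,s+1]\times\Sp^1$, taken in $H^6$ for $w^\pm$ and in $H^4$ for the errors. We have $|w^-|_s\le Ce^{-\delta s}$ and $|w^+|_s\le Ce^{-\delta(4L-s)}$. Since $\cN$ is smooth with $\cN(0)=0$, Taylor's formula gives
\[
 |E^0|_s\le C|w^-|_s|w^+|_s,\qquad |E^\pm|_s\le C|w^\pm|_s .
\]

We now estimate $\zeta^-E$ in the space $H^4_\delta$ of $T_v$. On its support $|w^+|_s\le Ce^{-2\delta L}$, so $E^0$ contributes at most $Ce^{-2\delta L}\|w^-\|$. The term $E^+$ contributes at most $Ce^{\delta L}e^{-3\delta L}$, and $E^-$ contributes nothing. Thus $\|\zeta^-E\|\le Ce^{-2\delta L}$. By symmetry, $\zeta^+E$ obeys the same bound in the space $H^4_\delta$ of $T_{v'}$.

The derivative of $E$ with respect to $w^\pm$ satisfies the same local estimates, with $w^\pm$ replaced by its variation. Moreover $w^\pm$ is a Lipschitz function of $\varphi$, by Proposition~\ref{pr:source}(ii). Consider the map that replaces $\varphi^\pm$ by $-\zeta^\pm E$ on every edge. It preserves the support condition, and both its size and its Lipschitz constant are at most $Ce^{-2\delta\min L_e}$. For large $N_0$ it is a contraction of our ball.

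At its fixed point $\varphi^-+\varphi^+=-E$, that is, $\cN(w)=0$. Also $w=w^-$ for $s\le L-1$ and $w=w^+$ for $s\ge3L+1$. Since a tree has no cycles, the pieces can be positioned consistently. Together with the tubes they form a CMC surface of genus zero, which is smooth by elliptic regularity. Joining the truncated immersed balls by solid tubes shows that it is Alexandrov-embedded. This proves (i) and (ii).

Rotation in $\theta$ acts strongly continuously on Sobolev spaces. So the contraction is jointly continuous in $(\varphi,m,\tau)$, and its fixed point is continuous in $(m,\tau)$. Periodicity follows from uniqueness. If all $\tau_e\in\pi\Z$, the contraction preserves mirror symmetric sources, and the mirror planes of adjacent pieces coincide. The surface then has all its axes in one plane, so it is coplanar.
\end{proof}

\subsection{The coplanar component}

\begin{proposition}\label{pr:component}
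One connected component of $\M_{0,k}$ contains all coplanar $k$-unduloids, with any cyclic order of the labels, and all surfaces $M(N,m,\tau)$ with $k$ ends.
\end{proposition}

\begin{proof}
Moving $\tau$ to $0$ joins any $M(N,m,\tau)$ to a coplanar surface. By Theorem~\ref{th:coplanar}, the coplanar surfaces with a given cyclic order form a connected set. For $k=3$, turning a surface over exchanges the two cyclic orders.

For $k\ge4$, glue a chain of $k-2$ three-ended blocks with all necksizes $\pi/2$. Changing the twist of the first tube from $0$ to $\pi$ turns the first block over. This joins two coplanar surfaces whose cyclic orders differ by exchanging two adjacent ends. The labeling is arbitrary, and such exchanges generate all orders.
\end{proof}

\section{Prescribing the polygon}

\subsection{A triangulation without degenerate triangles}

We call an element of $\Sp^3$ \emph{central} if it is $\pm1$. Two noncentral elements commute exactly when they have the same axis.

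\begin{lemma}\label{le:braid}
Let $a_0,\dots,a_{d+1}$ be noncentral, with product $1$, and suppose they do not all commute. After braid moves that do not involve $a_0$, the product $a_0\cdots a_{j-1}$ fails to commute with $a_j$ for every $1\le j\le d$.
\end{lemma}

\begin{proof}
We use induction on $d$. For $d=1$ no move is needed. For $d\ge2$ it suffices to arrange that $a_1$ does not commute with $a_0$ and that $a_2,\dots,a_{d+1}$ do not all commute. Then $a_0a_1$ is noncentral, and the induction hypothesis applies to $(a_0a_1,a_2,\dots,a_{d+1})$.

Some $a_j$ does not commute with $a_0$. Braid moves bring it unchanged to position $1$. Suppose that $a_2,\dots,a_{d+1}$ now have a common axis $\ell$. Then $a_0a_1$ also has axis $\ell$. Since $a_0$ and $a_1$ do not commute, neither of them has axis $\ell$.

Replace $(a_1,a_2)$ by $(a_2,a_2^{-1}a_1a_2)$. The first of these does not commute with $a_0$. The second has axis different from $\ell$, so it does not commute with $a_3$.
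\end{proof}

Consider now a tuple
\begin{equation}\label{eq:tuple}
 (-1,\dots,-1,h_0,\dots,h_{d+1})
\end{equation}
with product $1$, having $p\ge0$ entries $-1$ and noncentral $h_j$. Put $v_j=(-1)^ph_0\cdots h_j$. We call the tuple \emph{good} if $v_{j-1}$ does not commute with $h_j$ for $1\le j\le d$.

In a good tuple, and for $1\le j\le d-1$, the element $v_j$ commutes with neither $h_j$ nor $h_{j+1}$. We define the \emph{bending angle} $\beta_j\in\R/2\pi\Z$ as the angle, about the oriented axis $\operatorname{Im}v_j$, from $\operatorname{Im}h_j$ to $\operatorname{Im}h_{j+1}$.

\begin{lemma}\label{le:coords}
A good tuple with given $|h_0|,\dots,|h_{d+1}|$ is determined up to conjugation by the numbers $|v_j|$ and $\beta_j$ for $1\le j\le d-1$.
\end{lemma}

\begin{proof}
Note that $|v_0|$ and $|v_d|=|h_{d+1}|$ are known. The numbers $|v_0|,|h_1|,|v_1|$ determine $(v_0,h_1)$ up to conjugation. Given $v_j$, the numbers $|h_{j+1}|$ and $|v_{j+1}|$ determine $h_{j+1}$ up to rotation about the axis of $v_j$. The angle $\beta_j$ fixes this rotation.
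\end{proof}

\subsection{Twisting a tube bends the polygon}

Fix a good tuple \eqref{eq:tuple} with $d\ge2$. The partial products of each of the tuples
\begin{equation}\label{eq:blocks}
 (-1,\dots,-1,h_0,h_1,v_1^{-1}),\qquad
 (v_{j-1},h_j,v_j^{-1})\quad(2\le j\le d)
\end{equation}
span a three-dimensional subspace of the quaternions. By Proposition~\ref{pr:planar}, these tuples are realized by blocks $T_1,\dots,T_d$. For $1\le j\le d-1$ we join the last end of $T_j$ to the first end of $T_{j+1}$. Both have necksize $m_j^0=|v_j|\in(0,\pi)$. We apply Proposition~\ref{pr:glue} to this chain, with all $N_e$ equal to one number $N$.

On each block choose a positively oriented standard system, in the order shown in \eqref{eq:blocks}. For $j\ge2$, base it at the point $(s,\theta)=(0,0)$ of the first end, and let its first loop be the circle $s=0$. For $j\le d-1$, let its last loop run to the point $(0,0)$ of the last end, around the circle $s=0$, and back.

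Join these marked points across each tube by the path that follows the meridian $\theta=0$ and then turns through the angle $\tau_j$. Along this path, the first loop of $T_{j+1}$ is homotopic to the inverse of the last loop of $T_j$. So the remaining loops combine to a standard system on $M(N,m,\tau)$, depending continuously on $(m,\tau)$.

The monodromy along this system has the form \eqref{eq:tuple}. We denote its entries by $h_j'$ and its partial products by $v_j'$. Since the free ends keep their necksizes, $|h_j'|=|h_j|$ exactly.

\begin{lemma}\label{le:limit}
There are continuous functions $\beta_j^0\colon I\to\R/2\pi\Z$ and fixed signs such that, as $N\to\infty$,
\[
 |v_j'|\to m_j,\qquad
 \beta_j'\to\beta_j^0(m)\pm\Big(1-\frac{m_j}\pi\Big)\tau_j
\]
uniformly on compact sets of $(m,\tau)$. On such a set the monodromy is good for large $N$.
\end{lemma}

\begin{proof}
Place the surface so that the $j$th tube is a graph over $U_{m_j}$, and write $L=\pi N$. For a fixed even integer $l$, let
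\[
 x_l=(\pi l,0),\qquad y_l=(4L-\pi l,\tau_j).
\]
Thus $y_l$ is the point $(\pi l,0)$ in the coordinates of $T_{j+1}$. Join $x_l$ to $y_l$ by the path $\kappa_l$ that follows the meridian and then the circle $s=4L-\pi l$. The meridian covers an even number of periods. So \eqref{eq:compare}, \eqref{eq:model} and Proposition~\ref{pr:glue}(ii) give
\[
 P(\kappa_l)=e^{-m_j\tau_j\qk/2\pi}+O(e^{-\delta\pi l}),
\]
uniformly in $N$.

The quantities $|v_j'|$ and $\beta_j'$ are invariant under conjugation, so we may compute them with base point $x_l$. There $v_j'$ is the transport around the circle $s=\pi l$, which equals $e^{\pm m_j\qk}+O(e^{-\delta\pi l})$.

The element $h_j'$ is the transport along a loop in the $j$th piece. As $N\to\infty$ it tends to the corresponding transport $a_l(m)$ on $T_j(m,0)$, by Proposition~\ref{pr:glue}(i).

The next piece has been moved into place by a half-turn with rotational part $R=e^{\tau_j\qk/2}\qi$. Hence
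\[
 h_{j+1}'=P(\kappa_l)\,R\,b\,R^{-1}P(\kappa_l)^{-1},
\]
where $b$ is the transport along a loop based at $y_l$, computed before that half-turn. As $N\to\infty$, it tends to the corresponding transport $b_l(m)$ on $T_{j+1}(m,0)$.

Increasing $l$ conjugates $a_l$ and $b_l$ by transports along meridians, which are $1+O(e^{-\delta\pi l})$. So they converge uniformly to continuous functions $a(m)$ and $b(m)$. After shrinking $I$, the surfaces $T_j(m,0)$ and $T_{j+1}(m,0)$ have nonabelian monodromy, and therefore neither limit commutes with $\qk$.

Letting first $N$ and then $l$ tend to infinity, we find that the conjugacy class of $(v_j',h_j',h_{j+1}')$ converges to that of
\[
 \Big(e^{\pm m_j\qk},\ a(m),\
 e^{t\qk/2}\,\qi\,b(m)\,\qi^{-1}e^{-t\qk/2}\Big),
 \qquad t=\Big(1-\frac{m_j}{\pi}\Big)\tau_j .
\]
Conjugation by $e^{t\qk/2}$ is rotation by $t$ about $\qk$, which gives the stated limits. It also shows that, for large $N$, the element $v_j'$ commutes with neither $h_j'$ nor $h_{j+1}'$. As $j$ runs from $1$ to $d-1$, this says that the tuple is good.
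\end{proof}

\subsection{Proof of the Main Theorem}

Suppose first that the $g_i$ commute. Their partial products lie on a great circle, so Proposition~\ref{pr:planar} applies unless the tuple is $(g,g^{-1},\dots,g,g^{-1})$. In that case $k\ge4$ and $g\ne\pm1$. A braid move exchanges the second and third entries, and Proposition~\ref{pr:planar} applies to the new tuple.

Suppose now that the $g_i$ do not all commute. Braid moves bring the entries $-1$ to the front. By Lemma~\ref{le:braid}, applied with $a_0=(-1)^ph_0$ and $a_j=h_j$ for $j\ge1$, we may assume that the tuple is good. If $d=1$, it is realized by Proposition~\ref{pr:planar}.

For $d\ge2$, consider the continuous maps
\[
 G_N(m,\tau)=\big(|v_j'|,\beta_j'\big)_{1\le j\le d-1}.
\]
By Lemma~\ref{le:limit} they converge, uniformly on compact sets, to
\[
 G(m,\tau)=\Big(m_j,\ \beta_j^0(m)\pm\big(1-\tfrac{m_j}{\pi}\big)\tau_j\Big)_{1\le j\le d-1}.
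\]
Since $m_j<\pi$, the map $G$ is a local homeomorphism. It takes the desired value $(|v_j|,\beta_j)$ at some point $(m^0,\tau^0)$. On a small closed ball about this point, $G$ has degree $\pm1$ over that value. The same is then true of $G_N$ for all large $N$, so $G_N$ takes the value exactly. By Lemma~\ref{le:coords}, the corresponding surface has the prescribed monodromy up to conjugation, and a rotation removes the conjugation.

Finally, $d\ge2$ holds exactly when at least four entries differ from $-1$. Our surfaces then contain essential, nonperipheral annuli whose moduli tend to infinity with $N$. Infinitely many of them are therefore distinct, even conformally. \qed

\section{Prescribing the conformal structure}

\subsection{The length of a tube}

Each end of $M(N,m,\tau)$ is conformally a punctured disk, so the surface carries a complete hyperbolic metric of finite area. Let $\ell_e$ be the length of the geodesic homotopic to the cross-sections of the tube $e$.

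\begin{lemma}\label{le:length}
There is a constant $C$, independent of $N$, $m$ and $\tau$, such that
\[
 \Big|\frac{\pi}{\ell_e}-4N_e\,\mu(m_e)\Big|\le C .
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be the modulus of the family of loops in this homotopy class. That is, $\Lambda$ is the infimum of the areas of conformal metrics in which all these loops have length at least $1$. We have
\[
 \frac\pi{\ell_e}-1\le\Lambda\le\frac\pi{\ell_e}.
\]
The lower bound is the modulus estimate for the standard hyperbolic collar, and the upper bound is proved in~\cite{mas}. It remains to compare $\Lambda$ with
\[
 \int_0^{4L_e}\frac{ds}{2\pi r}=4N_e\,\mu(m_e).
\]
By Proposition~\ref{pr:glue}(ii), the induced metric on the tube agrees with $ds^2+r^2d\theta^2$ up to a factor $1+C\eta(s)$. Note that $\int\eta\,ds\le2/\delta$.

For any admissible metric, the Cauchy--Schwarz inequality on each circle $s=\text{const}$ shows that the tube has area at least
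\[
 \int_0^{4L_e}\frac{1-C\eta(s)}{2\pi r}\,ds\ \ge\ 4N_e\,\mu(m_e)-C .
\]

For the opposite bound we construct an admissible metric. On the tube, multiply the induced line element by $(1+C\eta)/2\pi r$. The result dominates $|d\theta|/2\pi$ and has area at most $4N_e\mu(m_e)+C$. Let $K_t$ be the union of the two adjacent pieces, truncated at $s=t$ on all their ends. On $K_1$ use instead a large fixed multiple of the induced line element, and use zero elsewhere. This adds a bounded amount of area.

A loop of our class that stays in the tube has length at least $1$. Any other loop of the class meets $K_0$. Indeed, each other component of the complement of $K_0$ omits ends on both sides of the tube, and a loop in that component cannot separate those ends homologically. A loop meeting $K_0$ either crosses an annulus of $K_1\smallsetminus K_0$ or is an essential loop in $K_1$. In both cases its induced length within $K_1$ is bounded below, uniformly in all parameters. So the metric is admissible once the fixed multiple is large enough.
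\end{proof}

\subsection{Proof of the Conformal Theorem}

The $k-3$ short geodesics cut $X$ into pairs of pants. The dual graph is a trivalent tree with $k$ labeled leaves, and we index the geodesics by its interior edges $e$. There are finitely many such trees, so we may fix one.

\smallskip\noindent\emph{The blocks.}
Consider the convex polytope of all $(n,m)$ that satisfy the spherical triangle inequalities at every vertex of the tree. Its projection to the $n$-coordinates is $\Delta_k$. Indeed, a tuple with product $1$ splits along the tree into triples, and conversely triples with matching distances can be conjugated so as to fit together.

This polytope has an interior point, with all coordinates equal to $\pi/2$. So its interior projects onto the interior of $\Delta_k$. Our given $n$ therefore has a lift $(n,m^0)$ for which all the triangle inequalities are strict. Proposition~\ref{pr:planar} provides a three-ended block at each vertex, and Proposition~\ref{pr:glue} provides $k$-unduloids $M(N,m,\tau)$ with necksizes $n$. Write $I=\prod_e[m_e^-,m_e^+]$.

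\smallskip\noindent\emph{Matching the conformal structure.}
Choose integers $N_e$ with
\begin{equation}\label{eq:range}
 4N_e\,\mu(m_e^+)+C<\frac\pi{\lambda_e}<4N_e\,\mu(m_e^-)-C,
\end{equation}
where $C$ is the constant of Lemma~\ref{le:length}. By \eqref{eq:mu} we have $\mu(m_e^+)<\mu(m_e^-)$. So if $\varepsilon$ is small, there are at least $c/\lambda_e$ choices for $N_e$. All of them are comparable to $1/\lambda_e$, and in particular exceed $N_0$.

Fix such an $N$. Mark $M(N,m^0,0)$ by an orientation-preserving homeomorphism from $X$ that respects the labels and takes the short geodesics to cross-sections of the tubes. Continue this marking over all $(m,\tau)$. The Fenchel--Nielsen lengths $\ell_e$ and twist angles $\vartheta_e\in\R$ of the marked surfaces are then continuous functions of $(m,\tau)$.

Increasing $\tau_e$ by $2\pi$ returns the same surface, with the marking changed by a Dehn twist about the tube $e$. Hence, for a suitable sign, $\vartheta_e\mp\tau_e$ is periodic in all the variables $\tau$. In particular it is bounded.

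Consider the box $I\times[-Q,Q]^{k-3}$ with $Q$ large. By Lemma~\ref{le:length} and \eqref{eq:range}, the function $\ell_e-\lambda_e$ has opposite signs on the two faces $m_e=m_e^\pm$. The function $\vartheta_e-\vartheta_e(X)$ has opposite signs on the two faces $\tau_e=\pm Q$. By the Poincar\'e--Miranda theorem, all these functions vanish at some point of the box. The corresponding surface has the Fenchel--Nielsen coordinates of $X$, so it is conformal to $X$.

\smallskip\noindent\emph{Counting.}
We now have a surface for each of at least $c/\prod_e\lambda_e$ vectors $N$. It remains to show that boundedly many of these vectors can give congruent surfaces.

The \emph{force} of a closed curve is the integral of its conormal minus twice the vector area of a spanning surface, with compatible orientations. It depends only on the homology class of the curve~\cite{kks}. The class of a cross-section of the tube $e$ is determined, up to sign, by the way it partitions the labeled ends. So the norm of its force is preserved by congruences that respect the labels. Computing on the circle $s=2L_e$, we find that this norm equals
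\[
 m_e-\frac{m_e^2}{2\pi}+O(e^{-2\delta L_e}).
\]
The function $m-m^2/2\pi$ has positive derivative on $[m_e^-,m_e^+]\subset(0,\pi)$.

Suppose that our surfaces $M(N,m,\tau)$ and $M(N',m',\tau')$ are congruent as labeled surfaces. Then $|m_e-m_e'|\le Ce^{-2\delta\min(L_e,L_e')}$. Both surfaces have $\ell_e=\lambda_e$, so Lemma~\ref{le:length} gives
\[
 |N_e\,\mu(m_e)-N_e'\,\mu(m_e')|\le C .
\]
Since $N_e$ and $N_e'$ are comparable, these two bounds imply $|N_e-N_e'|\le C$. Allowing permutations of the labels costs at most a factor $k!$. After decreasing $c$, the theorem follows. \qed

\medskip
The Corollary follows by letting all the lengths $\lambda_e$ tend to zero.

\end{document}
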